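# The category of perverse sheaves determines the variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** The perverse sheaves on a complex projective variety form an abelian category. We show that in dimension at least two this category, with no further structure, remembers the Zariski topology, the support of every object and, on a smooth variety, its characteristic cycle. Two normal projective varieties of dimension at least two have equivalent categories of perverse sheaves if and only if they are isomorphic as schemes. The proof is microlocal. An equivalence gives rise to a contact transformation, and the hard Lefschetz theorem forces it to be a point transformation.

## 0. Introduction.

This paper is about the geometry that can be read off from the abelian category $\mathrm P(X)$ of perverse sheaves on a complex variety $X$. Gelfand, MacPherson and Vilonen [GMV] set out to describe this category by Morse data along Lagrangian subvarieties of $T^*X$. Kashiwara and Vilonen [KV] proved that only the strata of codimension at most two in these Lagrangians matter. Both results go from the geometry to the category. We go in the opposite direction, and show that supports and characteristic varieties are intrinsic to the category.

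**Theorem.** *Let $X$ and $Y$ be irreducible complex projective varieties, with arbitrary singularities, and let $\dim X\ge 2$. For every $\mathbb C$-linear equivalence $\Phi:\mathrm P(X)\to \mathrm P(Y)$ there is a Zariski homeomorphism $h:X\to Y$ such that $\operatorname{supp}\Phi F=h(\operatorname{supp}F)$ for all $F$. If $X$ and $Y$ are normal, $h$ comes from an isomorphism of schemes. If they are smooth, $\Phi$ preserves characteristic cycles. Conversely, varieties that are isomorphic as schemes have equivalent categories of perverse sheaves.*

The difficulty is to recognize the skyscraper sheaves. Microlocal geometry is invariant under contact transformations, and these can turn points into hypersurfaces. Three examples show that the problem is real.

1. Modulo constant sheaves, the Radon transform is an exact equivalence between the perverse sheaves on $\mathbb P^n$ and those on the dual space. It exchanges points and hyperplanes [Br].
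2. There is an equivalence of the constructible derived categories of these two spaces that takes skyscrapers to sheaves with full support [DS].
3. The nontrivial rank one local system on the complement of a smooth conic in $\mathbb P^2$ extends to a simple perverse sheaf $F$ with $\operatorname{RHom}(F,F)=\mathbb C$. Thus Ext algebras do not single out points.

Here is the idea of the proof. Consider the sheaves $F_y=\Phi^{-1}\delta_y$ on $X$. Although $\Phi$ is an abstract functor, a dense set of them forms an algebraic family $K$ on a product $X\times T$ (§2). This family does not degenerate (§3) and has no base points (§4). Its characteristic variety contains the graph of a generically defined contact transformation between $X$ and $T$. An ample class $\eta$ on $X$ acts on $K$ in the same way as some class $\eta'$ on a compactification of $T$, and hard Lefschetz makes $\eta'$ nonnegative (§5). On the other hand, a relation on the characteristic cycle shows that $\eta$ and $\eta'$ have degrees of opposite sign along the contact transformation. So both degrees vanish, and $K$ is supported on a graph (§6).

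The model for such a theorem is Gabriel's reconstruction of a scheme from its sheaves of modules [Ga]; see also [BO]. The closest earlier result is due to Kollár, Lieblich, Olsson and Sawin [KLOS]. They recover a normal proper variety from its Zariski topology, and hence from its category of constructible étale sheaves. In that category the simple objects are supported at points, whereas simple perverse sheaves have supports of every dimension. We use their theorem in the last step. Orlov asked whether a smooth variety is determined by its derived category of coherent $\mathcal D$-modules, and Arinkin proved this for abelian varieties [F]. Our theorem gives such a reconstruction from the abelian category of regular holonomic modules on any smooth projective variety of dimension at least two. Harr [Ha] treats a related problem for graphs and topological surfaces. The sign argument of §6 is modelled on the way Kähler classes are compared across birational correspondences of hyperkähler manifolds [Hu].

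The hypothesis on the dimension is necessary, since for a smooth projective curve $\mathrm P(X)$ depends only on the genus. We do not treat non-projective varieties, and we do not determine the equivalences that preserve all supports.

## 1. Characteristic varieties and vanishing cycles

This section collects the known results that we need. Varieties are complex, quasi-projective, reduced and irreducible, and points are closed points. Sheaves are sheaves of $\mathbb C$-vector spaces in the classical topology. We write $\mathrm D(X)$ for the bounded derived category of algebraically constructible complexes, $\mathbb D$ for Verdier duality and $\omega_X$ for the dualizing complex. All functors are derived, and equivalences are $\mathbb C$-linear.

By [Be], $\mathrm D(X)=D^b(\mathrm P(X))$. An equivalence of categories of perverse sheaves therefore extends to the derived categories. For the skyscraper $\delta_x$, the complex $\operatorname{RHom}(F,\delta_x)$ is dual to the stalk $F_x$, and $\operatorname{RHom}(\delta_x,F)$ is the costalk. Stalks and costalks each detect the zero object, and each is nonzero on a constructible set.

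Let $Q$ be smooth. A complex $F\in \mathrm D(Q)$ has a characteristic variety $\operatorname{Char}(F)\subset T^*Q$ and a characteristic cycle $\operatorname{CC}(F)$, see [KS]. The cycle carries the same information as the function $x\mapsto\chi(F_x)$. If $F$ is perverse, the cycle is effective with support $\operatorname{Char}(F)$. Non-characteristic inverse images preserve perversity up to shift and commute with $\operatorname{CC}$. So for perverse sheaves the usual estimate for the characteristic variety of such an inverse image is an equality.

**Theorem 1.1** (Massey [Ma, §4]). *Let $u$ be holomorphic near $x$, with $u(x)=0$. Then $du_x\in\operatorname{Char}(F)$ if and only if $x$ lies in the support of the vanishing cycles $\phi_uF$.*

The next statement is a case of the codimension two principle of [GMV, Theorem 6.4].

**Proposition 1.2.** *Let $F$ be simple perverse. Then $\operatorname{Char}(F)$ is not the union of two nonempty collections of components that meet in codimension at least two.*

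*Proof.* The complex $\mu hom(F,F)[\dim Q]$ is perverse and supported on $\operatorname{Char}(F)$ [KS, 10.3.20]. Hence $\operatorname{End}(F)=H^0(T^*Q,\mu hom(F,F))$ does not change when we remove a closed subset of codimension two in $\operatorname{Char}(F)$. If the remainder were disconnected, the identity would split into two nonzero pieces. ∎

We say that $\gamma\in H^2(Q,\mathbb C)$ *acts trivially* on $F$ if its image in $\operatorname{Ext}^2(F,F)$ is zero. Let $\mathbb P\Lambda\subset\mathbb PT^*Q$ be the projectivization of $\Lambda=\operatorname{Char}(F)$, and put $\zeta=c_1(\mathcal O(1))$.

**Proposition 1.3.** *If $\gamma$ acts trivially on $F$, there are complex numbers $c_i$, indexed by the components $\Lambda_i$ of $\Lambda$, such that in the Borel–Moore homology of $\mathbb P\Lambda$*
$$\gamma\cap[\mathbb P\operatorname{CC}(F)]=\zeta\cap\sum_i c_i[\mathbb P\Lambda_i].$$

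*Proof.* Let $\pi:T^*Q\to Q$ be the projection. The cycle $\operatorname{CC}(F)$ is the image of the identity under a morphism $R\mathcal Hom(F,F)\to\pi_*R\Gamma_\Lambda(\pi^{-1}\omega_Q)$ of complexes on $Q$ [KS, §9.4]. The induced map on cohomology is $H^*(Q)$-linear, so $\gamma\cap\operatorname{CC}(F)=0$ in the Borel–Moore homology of $\Lambda$. Remove the zero section and apply the Gysin sequence of the $\mathbb C^*$-bundle over $\mathbb P\Lambda$. ∎

Hard Lefschetz holds for all semisimple perverse sheaves [Sa], [Mo]. We need only the following consequence.

**Theorem 1.4.** *Let $F$ be a semisimple perverse sheaf on a projective variety. If an ample rational class acts trivially on $F$, then the hypercohomology $H^i(F)$ vanishes for $i\neq0$.*

**Theorem 1.5** [KLOS]. *Every Zariski homeomorphism between normal complex projective varieties of dimension at least two comes from an isomorphism of schemes.*

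## 2. Families of perverse sheaves

In this section we put a dense set of the sheaves $\Phi^{-1}\delta_y$ into one algebraic family.

Let $Q$ and $T$ be smooth. A complex $K$ on $Q\times T$ is *non-characteristic over $T$* if $\operatorname{Char}(K)$ contains no covector $(0,\tau)$ with $\tau\neq0$. Every complex has this property over a dense open subset of $T$. We call $K$ a *family* if, in addition, all its fibres $K_t$ are perverse. We fix an embedding of $X$ in a projective space $\mathbb P$. A family on $X$ is a family on $\mathbb P$ supported on $X\times T$.

The following properties are standard [KS, §§5.4, 9.4, 10.3], [Gi].

* Families pull back to families along morphisms of smooth varieties $T'\to T$.
* The complex $K[\dim T]$ is perverse, and $\operatorname{CC}(K_t)$ varies continuously with $t$. If all $K_t$ are simple, then $K[\dim T]$ is simple.
* For a family on $X$, the groups $H^*(X,K_t)$ form local systems on $T$.
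* Let $K$ be a family over a punctured curve $C-\{b\}$. Its nearby cycles $\psi_bK$ are perverse, and $\operatorname{CC}(\psi_bK)=\lim \operatorname{CC}(K_t)$. An extension of $K$ is non-characteristic at $b$ exactly when $K_b\to\psi_bK$ is an isomorphism.

Let $p$ and $q$ be the projections of $X\times Z$ to $X$ and $Z$, where $Z$ is any parameter space. For $B\in\mathrm D(X\times Z)$ and $G\in \mathrm D(X)$ put $\mathcal H(B,G)=q_*R\mathcal Hom(B,p^!G)$. Then
$$i_z^!\mathcal H(B,G)=\operatorname{RHom}(B_z,G),\qquad R\Gamma(Z,\mathcal H(B,G))=\operatorname{RHom}(p_!B,G).\tag{2.1}$$

A family $K$ on $X$ defines two functors from $\mathrm D(T)$ to $\mathrm D(X)$:
$$\Psi_!A=p_!(K\otimes q^*A),\qquad \Psi_*A=p_*(K\otimes q^*A).$$
The right adjoint of $\Psi_!$ is $\mathcal H(K,-)$. The complex $M=\mathbb DK[-2\dim T]$ is a family with fibres $\mathbb DK_t$, and $K\otimes q^*A=R\mathcal Hom(M,q^!A)$. So $\Psi_*$ has the left adjoint
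$$\Psi^LG=q_*(M\otimes p^*G),\qquad (\Psi^LG)_t=\operatorname{RHom}(G,K_t)^\vee.$$

From now on we fix an equivalence $\Phi:\mathrm P(X)\to\mathrm P(Y)$ as in the Theorem. For perverse $F$ and $G$, the group $\operatorname{Ext}^i(F,G)$ is dual to $H^{-i}(X,F\otimes\mathbb DG)$. It vanishes for $i>2\dim X$, and it is nonzero for $i=2\dim X$ and $F=G=\mathrm{IC}_X$. Hence $X$ and $Y$ have the same dimension $n\ge2$.

Put $F_y=\Phi^{-1}\delta_y$ and $\Omega=\Phi^{-1}\omega_Y$. The $F_y$ are simple and mutually orthogonal, and
$$\operatorname{RHom}(F_y,F_y)=\operatorname{RHom}(F_y,\Omega)=\mathbb C.$$

**Lemma 2.1.** *Only finitely many simple perverse sheaves $F$ on $\mathbb P$ with $\operatorname{Ext}^1(F,F)=0$ have a given characteristic cycle.*

*Proof.* The cycle determines a Whitney stratification for which $F$ is constructible. It also determines the support of $F$ and its generic rank there. Deligne's construction of the intersection complex then bounds all the stalks.

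Triangulate the stratification. Our sheaves become objects with bounded cohomology in the derived category of the incidence algebra, which has finite dimension and finite global dimension [KS, §8.1]. They are thus represented by complexes of projectives whose terms come from a finite list. For fixed terms the differentials form an affine algebraic set. In it, the isomorphism class of a complex without self-extensions is open. ∎

**Lemma 2.2.** *There are countably many families $K$ on $X$ whose fibres include all the $F_y$ and which have the following properties. The fibres of each family are simple and pairwise non-isomorphic. The map $t\mapsto\operatorname{CC}(K_t)$ is a finite étale map $T\to S$ onto a locally closed subvariety of a Chow variety. Finally $\mathcal H(K,\Omega)\cong\omega_T$.*

*Proof.* Effective conic Lagrangian cycles lying over $X$ are parametrized by Chow varieties of the projective completion of $T^*\mathbb P$. By generic smoothness and Noetherian induction, we divide these parameter spaces into countably many smooth varieties $S$. We do this so that $\mathbb P\times S$ has a Whitney stratification with three properties:

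* its strata are submersive over $S$;
* the complex $p^*\Omega$ and the constructible function of the universal cycle are constructible for it;
* each cycle lies in the conormal bundles of the strata of its fibre.

Thom's isotopy lemma now transports perverse sheaves along paths in $S$.

Consider the isomorphism classes of simple $F$ with $\operatorname{CC}(F)\in S$ and $\operatorname{RHom}(F,F)=\operatorname{RHom}(F,\Omega)=\mathbb C$. By Lemma 2.1 they form a finite covering space of $S$. Its components $T$ are algebraic by Riemann's existence theorem. Locally on $T$ there is a tautological family, whose automorphisms are scalars. We remove the automorphisms by choosing a generator of $\operatorname{Hom}(F,\Omega)$. The local families then glue, because perverse sheaves form a stack. The chosen generators give $\mathcal H(K,\Omega)\cong\omega_T$. ∎

**Lemma 2.3.** *In each of these families, the set $T'$ of points $t$ for which $\Phi K_t$ is a skyscraper is constructible.*

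*Proof.* Otherwise there is a closed subvariety $Z\subset T$ in which both $T'\cap Z$ and its complement are dense. Choose a countable dense set of points $t_i\in Z-T'$ such that the supports of the $\Phi K_{t_i}$ all have the same dimension $d\geq1$.

Let $H$ be a very general linear section of $Y$ of codimension $d$. It meets each of these supports in a nonempty finite set of general points, so $H^*(H,\Phi K_{t_i})\ne0$. The group $H^*(H,\Phi K_t)$ is dual to $\operatorname{RHom}(K_t,\Phi^{-1}\omega_H)$. By (2.1) it is therefore nonzero on a dense open subset of $Z$.

Take finitely many such $H$ with empty intersection, and a point $t\in T'$ lying in all the corresponding open sets. The support of $\Phi K_t$ is a point lying on every $H$, which is absurd. ∎

Suppose that a family satisfies $K_t\cong F_{f(t)}$ for an injective map of sets $f:T\to Y$. Then $\mathcal H(K,F_y)$ and $\Psi^LF_y$ equal $\delta_t$ if $y=f(t)$, and they vanish if $y\notin f(T)$. By adjunction,
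$$(\Phi\Psi_!A)_{f(t)}=A_t,\qquad i^!_{f(t)}\Phi\Psi_*A=i_t^!A,\qquad(\Psi^LG)_t=(\Phi G)_{f(t)}.\tag{2.2}$$
Outside $f(T)$, the stalks of $\Phi\Psi_!A$ and the costalks of $\Phi\Psi_*A$ vanish.

It follows that $f$ and $f^{-1}$ preserve constructible sets. They also preserve dimension, because a constructible set has dimension greater than $d$ exactly when it contains infinitely many disjoint constructible sets of dimension at least $d$.

**Proposition 2.4.** *There is a family $K$ over a smooth variety $T$ of dimension $n$, with the properties listed in Lemma 2.2, such that $K_t\cong F_{f(t)}$ for an injective map $f:T\to Y$ with dense image.*

*Proof.* By the two lemmas, $Y$ is a countable union of constructible sets $f(Z)$, where $Z$ is a smooth locally closed subvariety of one of the sets $T'$. One of these sets is dense. Replace $S$ by a small open subset of the image of $Z$, and $T$ by the component of its preimage that lies in $Z$. ∎

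We keep this family for the rest of the paper. The map $f$ is not claimed to be algebraic over $\mathbb C$, and by Proposition 7.3 it need not be.

## 3. Degeneration along curves

We now show that every limit of the sheaves $K_t$ is again one of the $F_y$. We then deduce that $\Psi^L$ is a localization functor.

**Lemma 3.1.** *Let $Z\subset T$ be a smooth locally closed subvariety such that $j:f(Z)\to Y$ is locally closed. Form $\Psi_!,\Psi_*,\Psi^L$ with the restriction of $K$ to $Z$. Suppose that for all $A\in\mathrm D(Z)$ the map $\Phi\Psi_!A\to\Phi\Psi_*A$ is an isomorphism on $f(Z)$. Then $\Xi=j^*\Phi\Psi_*$ is a $t$-exact equivalence $\mathrm D(Z)\to \mathrm D(f(Z))$ that preserves stalks and costalks. Moreover*
$$\Phi\Psi_!=j_!\Xi,\qquad\Phi\Psi_*=j_*\Xi,\qquad\Psi^L=\Xi^{-1}j^*\Phi.$$

*Proof.* The first two formulas and the statement on stalks and costalks follow from (2.2). Since $f$ preserves dimensions, $\Xi$ is $t$-exact.

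Consider the maps
$$\operatorname{RHom}(A,\delta_t)\to\operatorname{RHom}(\Psi_*A,K_t)\to\operatorname{RHom}(\Psi_!A,K_t).$$
The composite is an isomorphism by (2.2), and the second map is one by hypothesis. So the first is an isomorphism. This says that the counit $\Psi^L\Psi_*A\to A$ is an isomorphism on stalks. Thus $\Xi$ is fully faithful. Its left adjoint $\Psi^L\Phi^{-1}j_*$ preserves stalks and so is conservative. Therefore $\Xi$ is an equivalence. The third formula follows from the second by taking left adjoints. ∎

Let $C\subset T$ be a smooth locally closed curve, with smooth completion $\bar C$. Every constructible subset of $f(C)$ is finite or cofinite. So $f(C)$ agrees, up to finitely many points, with an irreducible closed curve $C'\subset Y$.

**Proposition 3.2.** *For every $b\in\bar C$ the sheaf $\psi_bK$ is isomorphic to $F_y$ for some $y\in C'$, and its monodromy is trivial. Every point of $C'$ occurs in this way.*

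*Proof.* We may shrink $C$ at will, and we assume that $f(C)$ is a smooth open subset of $C'$. Put $B=\bar C-C$, and write $\theta$ for local monodromy. For a local system $L$ on $C$, the cone of $\Psi_!L\to\Psi_*L$ is
$$\bigoplus_{b\in B}\big[\psi_bK\otimes L\xrightarrow{\ \theta-1\ }\psi_bK\otimes L\big].\tag{3.1}$$

**Step 1.** Let $L$ have rank one. The complexes $\Phi\Psi_!L$ and $\Phi\Psi_*L$ are supported on $C'$, and both have a one-dimensional costalk at a general point $f(t)$. The map between these costalks is onto, because a morphism $\delta_t\to L[2]$ gives a morphism $K_t=\Psi_!\delta_t\to\Psi_!L[2]$. So $\Phi$ takes (3.1) to a complex with finite support.

The monodromy of $L$ at $b$ can be chosen freely. Hence $\Phi\psi_bK$ has finite support, and
$$\psi_bK=\bigoplus_yH_{b,y}\otimes F_y.$$
The vector space $H_b=\bigoplus_y H_{b,y}$ carries the monodromy. It is nonzero, since a limit of nonzero effective cycles is nonzero. We must show that $H_b=\mathbb C$ with trivial monodromy.

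**Step 2.** Remove from $C$ the finitely many points $t$ for which $F_{f(t)}$ occurs in some $\psi_bK$. Then remove three more general points, and call one of them $b_0$. At each new puncture $t$ we have $\psi_tK=K_t$. Now Lemma 3.1 applies to $C$.

The functor $\Xi$ preserves stalks and costalks, so it takes local systems to local systems of the same rank. Since $\mathcal H(K,\Omega)=\omega_C$, we have $\operatorname{Hom}(\Psi_!\mathbb C[2],\Omega)\ne0$. This means that $H^2_c(f(C),\Xi\mathbb C)\neq0$, so $\Xi\mathbb C=\mathbb C$.

Let $B'$ be the set of punctures of $f(C)$ in its smooth completion. The functor $\Phi$ takes (3.1) to the cone of $j_!\Xi L\to j_*\Xi L$. Comparing the lowest perverse cohomology, we get for each $y$
$$\sum_{b\in B}\dim(H_{b,y}\otimes L)^\theta=\sum_{b'\in B',\ b'\mapsto y}\dim(\Xi L)^{\theta_{b'}}.\tag{3.2}$$

**Step 3.** Let $g_b$ be the number of unipotent Jordan blocks of $H_b$, and let $u_b\le g_b$ be the number of those that have size one. Sum (3.2) over $y$. For $L=\mathbb C$ we find $\sum g_b=|B'|$.

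Next let $L$ be the self-extension of $\mathbb C$ given by $\alpha\in H^1(C)$. Then $\Xi L$ is given by a class $\alpha'\in H^1(f(C))$, and $\alpha\mapsto\alpha'$ is a linear isomorphism. The identity becomes
$$\sum_{\operatorname{res}_b\alpha\neq0}u_b=\#\{b':\operatorname{res}_{b'}\alpha'\neq0\}.$$
Each curve has at least three punctures, so on each side the residues define distinct hyperplanes. A general $\alpha$ gives $\sum u_b=|B'|$, whence $u_b=g_b$. A general $\alpha$ in the hyperplane $\operatorname{res}_b=0$ gives $u_b\le1$. So the unipotent part of each $H_b$ has dimension at most one.

Suppose that some $H_b$ has an eigenvalue $\lambda\neq1$. Take $L$ of rank one, with monodromy $\lambda^{-1}$ at $b$, monodromy $\lambda$ at $b_0$, and trivial monodromy at the other punctures. The left side of (3.2), summed over $y$, is at least $|B'|-1$. So $\Xi L$ is ramified at no more than one puncture. By (3.2) for $y=f(b_0)$, it is ramified at $f(b_0)$. But a rank one local system cannot be ramified at exactly one puncture.

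Thus $H_b=\mathbb C$ with trivial monodromy. The assertions about $C'$ follow from (3.2) with $L=\mathbb C$. ∎

Choose a smooth projective compactification $\bar T$ of $T$ on which the map to the Chow variety extends. Since $T\to S$ is finite, $T$ is the whole preimage of $S$ in $\bar T$. Choose a dense open set $V\subset Y$ contained in $f(T)$, and put $T_1=f^{-1}(V)$.

**Proposition 3.3.** *The set $T_1$ is open and satisfies the hypothesis of Lemma 3.1. Consequently $\Psi^L:\mathrm D(X)\to\mathrm D(T_1)$ is $t$-exact. It takes each simple perverse sheaf to a simple one or to zero, and distinct simple sheaves that are not killed remain distinct.*

*Proof.* By Proposition 3.2, the complement of $T_1$ in $T$ contains the limit points in $T$ of its curves. Being constructible, it is closed.

If a curve in $T_1$ tends to a point $b\in\bar T-T_1$, then its limit sheaf $F_y$ has $y\notin V$. For $b\in T$ this holds because $y=f(b)$. For $b\notin T$ it holds because $\operatorname{CC}(F_y)\notin S$.

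It suffices to check the hypothesis for $A=a_*L$, where $a:Z\to T_1$ is a smooth locally closed subvariety and $L$ is a local system. Choose a normal crossings compactification $k:Z\to\bar Z$ that maps to $\bar T$. Let $\partial\subset\bar Z$ be the preimage of $\bar T-T_1$. The cone of $\Psi_!A\to\Psi_*A$ is $p_*B$, where $B$ is the restriction of $k_*(K\otimes L)$ to $X\times\partial$.

By Lemma A.2, every fibre of $B$ lies in the triangulated category generated by the $F_y$ with $y\notin V$. Then (2.1) gives $\operatorname{RHom}(p_*B,F_y)=0$ for $y\in V$, as required.

The remaining statements follow from the formula $\Psi^L=\Xi^{-1}j^*\Phi$, in which $j$ is now an open embedding. ∎

## 4. The family has no base points

The complex $M$ is a family over $T_1$. Here we prove that it is also a family in the other direction. Its fibres $M_x=\Psi^L\delta_x$ are perverse sheaves on $T_1$. They are simple or zero, and the nonzero ones are pairwise distinct.

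**Proposition 4.1.** *For every morphism $g:X'\to X$ from a smooth variety, the complex $g^*M$ on $X'\times T_1$ is non-characteristic over $X'$.*

*Proof.* By Lemma A.3 it suffices to treat curves. We may therefore assume that $g:C\to X$ is the normalization of a closed curve in $X$. We write $M$ for $g^*M$. Fix $x\in C$. We must show that $M_x\to\psi_xM$ is an isomorphism of perverse sheaves.

**Step 1.** The map is injective. Otherwise $M_x\ne0$ and the map is zero. The map is the gluing datum of $M$ along $\{x\}\times T_1$, so $M_x$ is then a direct summand of $M$. Hence $M_x[1]$ is a summand of $q_*M[1]=\Psi^L(g_*\mathbb C[1])$. This contradicts $t$-exactness.

**Step 2.** It remains to show that the length of $\psi_xM$ is at most that of $M_x$. Choose an open set $j:C^0\to C$ that omits $x$ and at least three other points, on which $g$ is an embedding and $M$ is a family. If the fibres over $C^0$ vanish, there is nothing to prove. Assume they do not.

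For an irreducible local system $L$ on $C^0$ we have an exact sequence of perverse sheaves
$$0\to\bigoplus_{b\notin C^0}(\psi_bM\otimes L)^\theta\to j_!(M\otimes L)[1]\to j_{!*}\big((M\otimes L)[1]\big)\to0.$$
The last term has no nonzero subobject pulled back from $T_1$, because the fibres $M_{x'}$, $x'\in C^0$, are distinct simple sheaves. So ${}^pH^{-1}q_*$ of this term vanishes [BBD, 4.2.6]. We obtain an injection
$$(\psi_xM\otimes L)^\theta\hookrightarrow\Psi^L(g_*j_!L[1]).\tag{4.1}$$
The composition factors on the right are $\Psi^L(g_*j_{!*}L[1])$ and, for each puncture $b$, the sheaf $M_b$ taken $\dim L^{\theta_b}$ times. Factors equal to zero are omitted.

Let $\lambda\in\mathbb C^*$. Choose $L$ so that its monodromy at $x$ is a single large Jordan block with eigenvalue $\lambda^{-1}$, and so that it has no invariants at the other punctures. There are infinitely many irreducible $L$ of this kind. By Proposition 3.3 we can arrange that $\Psi^L(g_*j_{!*}L[1])$ is not a composition factor of $\psi_xM$.

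The left side of (4.1) is then the generalized $\lambda$-eigenspace of $\psi_xM$. It must vanish for $\lambda\neq1$, and for $\lambda=1$ its length is at most that of $M_x$. ∎

## 5. Positivity on the parameter space

In this section we extend $K$ across the boundary divisors of $T$, and we transfer an ample class from $X$ to the parameter space. Let $\eta\in H^2(X,\mathbb Q)$ be the hyperplane class.

**Proposition 5.1.** *The family $K$ extends to a family over an open set $T^0\subset\bar T$ whose complement has codimension at least two. All its fibres are among the $F_y$. There is a class $\eta'\in H^2(T^0,\mathbb C)$ such that $\eta-\eta'$ acts trivially on $K$.*

*Proof.* Extend $K[n]$ by the intermediate extension. Let $D$ be a divisor in $\bar T-T$, with local equation $u$. Choose a Whitney stratification adapted to $K$ and to $X\times D$. Over a dense open part of $D$, the strata lying over $D$ are submersive over it. There, every covector $(0,\tau)$ in $\operatorname{Char}(K)$ is a multiple of $du$, and $\psi_uK$ is a family whose fibres are the nearby cycles along transversal curves.

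By Proposition 3.2 these fibres are sheaves $F_y$ with trivial monodromy. So the intermediate extension has $\phi_uK=0$, and Theorem 1.1 excludes $(0,du)$. This gives the extension.

The map $\mathbb C_{T^0}\to q_*R\mathcal Hom(K,K)$ is an isomorphism on costalks, because $\operatorname{RHom}(K_t,K_t)=\mathbb C$. Hence $\operatorname{Ext}^2(K,K)=H^2(T^0,\mathbb C)$. We let $\eta'$ be the image of $\eta$ in this group. ∎

**Lemma 5.2.** *The cohomology $H^*(X,K_t)$ is nonzero and lies in degree zero.*

*Proof.* Since $\Phi\mathbb C_X\ne0$, there is a point $y$ with $H^*(X,F_y)=\operatorname{RHom}(\Phi\mathbb C_X,\delta_y)\neq0$. Apply Proposition 3.2 to a curve through $y$ that meets $V$. It shows that $F_y$ is a sheaf of nearby cycles of the family. So $F_y$ has the same cohomology as the $K_t$. The class $\eta$ acts trivially on $F_y$, and Theorem 1.4 gives the statement on degrees. ∎

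**Proposition 5.3.** *Let $z$ be an effective combination of complete curves in $T^0$, with integer coefficients. Then $\eta'\cdot z$ is not a negative rational number.*

*Proof.* Write $z=\sum_{i=1}^m a_iC_i$. Choose a smooth projective curve $C$ that maps onto each $C_i$, say with degree $d_i$. Pull $K$ back along these $m$ maps and take the fibrewise external product. We get a family $K'$ on $X^m$ over $C$, with simple fibres. Let $\eta_i$ be the pullback of $\eta$ from the $i$-th factor. The class $\sum (a_i/d_i)\eta_i$ acts on $K'$ as the class of degree $\eta'\cdot z$ on $C$.

Suppose that $\eta'\cdot z=-b$, with $b>0$ rational. Then the ample class $\sum(a_i/d_i)\eta_i+b[\mathrm{pt}]$ on $X^m\times C$ acts trivially on $K'$.

By Lemma 5.2, $q_*K'$ is a nonzero local system. Let $L$ be an irreducible local subsystem of it. The perverse sheaf $K'\otimes L^\vee[1]$ is semisimple, since tensor products of semisimple local systems are semisimple. The same ample class acts trivially on it. But its cohomology in degree $-1$ is $\operatorname{Hom}(L,q_*K')\neq0$. This contradicts Theorem 1.4. ∎

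## 6. The contact transformation

We now pass to cotangent bundles. Let $r:\tilde X\to X$ be a projective resolution that is an isomorphism over the smooth locus $U$. Put $N=r^*M$ on $\tilde X\times T^0$, and let $\Lambda=\operatorname{Char}(N)$.

By Proposition 4.1, $N$ is a family over $\tilde X$ on the open set $\tilde X\times T_1$. By Proposition 5.1, it is a family over $T^0$ on the open set $U\times T^0$. On both sets $N[n]$ is perverse, so its characteristic cycle is effective there. The two projections give morphisms
$$\pi_T:\mathbb P\Lambda|_{\tilde X\times T_1}\to\mathbb PT^*T_1,\qquad \pi_X:\mathbb P\Lambda|_{U\times T^0}\to\mathbb PT^*U.$$
All these spaces have dimension $2n-1$, and both maps pull $\mathcal O(1)$ back to $\mathcal O(1)$.

On a component of $\Lambda$ the pullbacks of the two symplectic forms agree up to sign. So a component dominates $T^*T$ if and only if it dominates $T^*\tilde X$. We call such a component *dominant*.

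**Lemma 6.1.** *There is exactly one dominant component $\Gamma$.*

*Proof.* For a proper map $g:X'\to X$ with $X'$ smooth, put
$$R_g=q_{13*}\big((g^*M)_{12}\otimes(g^*M)_{23}\big)\in \mathrm D(T_1\times T_1).$$
The tensor product is taken on $T_1\times X'\times T_1$, and it is non-characteristic by Proposition 4.1. The first projection of $\operatorname{Char}(R_g)$ therefore lies in the image of $\operatorname{Char}(g^*M)$ in $T^*T_1$. If $\dim X'<n$, this image is not dense. In that case the conormal bundle of the diagonal $\Delta$ is not a component of $\operatorname{Char}(R_g)$.

Let $\kappa(x,t)$ be the Euler characteristic of the stalk of $M$, which is also that of $K$. Orthogonality of the $K_t$ says that
$$\int_X\kappa(x,t)\,\kappa(x,t')\,d\chi(x)=1_\Delta(t,t').$$
The function $r_*1-1$ is an integral combination of functions $g_*1$ with $\dim X'<n$. It follows that the conormal bundle of $\Delta$ has multiplicity $\pm1$ in $\operatorname{CC}(R_r)$.

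We compute this multiplicity by Morse theory. Let $(\tau,-\tau)$ be a general conormal vector at $(t,t)$. Choose a function $u$ on $T_1\times T_1$ with this differential, such that the graph of $du$ is transverse to the conormal bundle. The complex $N_{12}\otimes N_{23}$ is perverse up to shift, and its characteristic variety is the sum of those of its factors.

Near the fibre over $(t,t)$, the covector $du$ lies in this characteristic variety exactly at the points $(t,x,t)$ for which $(x,\xi;t,\tau)\in\Lambda$ for some $\xi$. These points are finite in number. By Theorem 1.1, each has nonzero vanishing cycles, and by perversity these all lie in the same degree. Their direct sum is $(\phi_uR_r)_{(t,t)}$, which has Euler characteristic $\pm1$. So there is exactly one such point $x$.

Distinct dominant components are conormal to distinct subvarieties of $\tilde X\times T_1$, so they would give distinct points $x$. ∎

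Let $d_T$ and $d_X$ be the degrees of $\pi_T$ and $\pi_X$ on $\mathbb P\Gamma$. For $t\in T_1$, write $\mathbb P\Lambda_t$ for the fibre of $\mathbb P\Lambda$ over $t$. For general $t$ it is projective of pure dimension $n-1$.

**Lemma 6.2.** *For general $t$, every component $E$ of $\mathbb P\Lambda_t$ satisfies $\eta\cdot\zeta^{n-2}\cdot E=0$.*

*Proof.* The class $\eta-\eta'$ acts trivially on $N$. So Proposition 1.3 gives
$$(\eta-\eta')\cap[\mathbb P\operatorname{CC}(N[n])]=\zeta\cap\sum c_i[\mathbb P\Lambda_i].\tag{6.1}$$
We intersect this relation with two families of curves.

The map $\pi_T$ is proper. Take a general line in a general fibre of $\mathbb PT^*T_1$. Its preimage cuts out on $\mathbb P\operatorname{CC}(N[n])$ an effective cycle $z_T$ of complete curves. These curves lie over one point of $T$, so $\eta'\cdot z_T=0$. The degree of $\zeta$ on the preimage of the line in $\mathbb P\Lambda_i$ is $d_T$ for $\Lambda_i=\Gamma$, and it is zero otherwise. Thus (6.1) gives
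$$\eta\cdot z_T=c_\Gamma d_T.$$

The map $\pi_X$ need not be proper. However, the cycles $\operatorname{CC}(K_t)$ extend to a family of cycles over $\bar T$, and $\dim(\bar T-T^0)\le n-2$. So $\pi_X$ is proper outside a closed subset of $\mathbb PT^*U$ of dimension at most $(n-1)+(n-2)$. A general line in a general fibre misses this subset. Its preimage cuts out an effective cycle $z_X$ of complete curves, with $\eta\cdot z_X=0$. This time (6.1) gives
$$-\eta'\cdot z_X=c_\Gamma d_X.$$

Hence $\eta'\cdot z_X=-(d_X/d_T)\,\eta\cdot z_T$. Since $\eta\cdot z_T$ is a nonnegative integer, Proposition 5.3 forces it to be zero. Finally, $\eta\cdot z_T$ is a positive combination of the nonnegative numbers $\eta\cdot\zeta^{n-2}\cdot E$. ∎

**Proposition 6.3.** *For general $t$, the sheaf $K_t$ is a skyscraper.*

*Proof.* Let $E$ be a component of $\mathbb P\Gamma_t$. It maps generically finitely to $\mathbb PT^*_tT$. If its image in $X$ were not a point, a general hyperplane section would give $\eta\cdot\zeta^{n-2}\cdot E>0$. So the image is a point, and this point lies in $U$ because $\Gamma$ dominates $X$. Thus $\Gamma$ is conormal to a subvariety $Z$ that is generically finite over $T$. For general $t$, the set $\mathbb P\Gamma_t$ is a finite union of projective spaces lying over points of $U$, and $\pi_T$ is finite on it.

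Suppose that another component of $\Lambda$ meets $\Gamma$ in codimension one, along a set that dominates $T$. Since $n\ge2$, this set is not contained in the zero section. For general $t$ we get a component $E$ of $\mathbb P\Lambda_t$ that is not dominant and that meets $\mathbb P\Gamma_t$ in dimension $n-2$.

Then $\pi_T(E)$ has dimension exactly $n-2$. The fibres of $E\to\pi_T(E)$ have positive dimension, and they meet $\mathbb P\Gamma_t$. By Lemma 6.2, a general fibre has finite image in $X$. So it contains a complete curve lying over a single point $x\in U$, that is, a curve in the projective space $\mathbb P(T_x^*U\oplus T^*_tT)$. The class $\zeta$ is ample on this space, but it is trivial on the fibres of $\pi_T$. This is a contradiction.

After shrinking $T$, we conclude that over $U\times T$ the component $\Gamma$ meets the other components in codimension at least two. The sheaf $M[n]$ is simple. By Proposition 1.2, its characteristic variety over $U\times T$ is $\Gamma$. Hence its support is the closure of $Z$. So a general $K_t$ is simple with finite support. ∎

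## 7. Reconstruction of the variety

We can now prove the results stated in the introduction.

**Theorem 7.1.** *Let $X$ and $Y$ be projective varieties with $\dim X\geq2$, and let $\Phi:\mathrm P(X)\to\mathrm P(Y)$ be an equivalence. There is a unique Zariski homeomorphism $h:X\to Y$ with $\Phi\delta_x\cong\delta_{h(x)}$. For all $F$, the stalk and costalk of $F$ at $x$ are isomorphic to those of $\Phi F$ at $h(x)$.*

*Proof.* By Proposition 6.3, $F_y$ is a skyscraper for all $y$ in a dense open subset of $Y$. Join an arbitrary point $y$ to this open set by an irreducible curve. By Proposition 3.2, $F_y$ is a sheaf of nearby cycles of a family of skyscrapers. It is therefore a skyscraper.

The same argument applies to $\Phi^{-1}$, so we obtain a bijection $h$. Stalks and costalks are computed by $\operatorname{RHom}$ with skyscrapers, so they are preserved, and so are supports. The supports of perverse sheaves are exactly the Zariski closed sets. Hence $h$ is a homeomorphism. ∎

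**Theorem 7.2.** *If $X$ and $Y$ are normal, then $h$ comes from an isomorphism of schemes. If they are smooth, the induced isomorphism of schemes $T^*X\to T^*Y$ takes $\operatorname{CC}(F)$ to $\operatorname{CC}(\Phi F)$ for every $F$. In particular, for every conic Lagrangian $\Lambda$, the functor $\Phi$ identifies the perverse sheaves with characteristic variety in $\Lambda$ with those with characteristic variety in the image of $\Lambda$.*

*Proof.* The first statement follows from Theorems 7.1 and 1.5. The characteristic cycle is obtained by expanding the function $x\mapsto\chi(F_x)$ in local Euler obstructions. The function is preserved by Theorem 7.1. The local Euler obstruction is an intersection number on the Nash blow-up [GS], so it is preserved by isomorphisms of schemes. ∎

**Proposition 7.3.** *Every isomorphism of schemes between projective varieties $X$ and $Y$ is induced by an equivalence $\mathrm P(X)\to\mathrm P(Y)$.*

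*Proof.* Such an isomorphism identifies $Y$ with the conjugate $X^\sigma$ of $X$ by a field automorphism $\sigma$ of $\mathbb C$. By the Riemann–Hilbert correspondence, $\mathrm P(X)$ is the category of algebraic regular holonomic $\mathcal D_{\mathbb P}$-modules supported on $X$. Conjugating these modules gives a $\sigma$-linear equivalence $\mathrm P(X)\to\mathrm P(X^\sigma)$ that respects supports. Composing with the change of coefficients by $\sigma^{-1}$ makes it linear. ∎

**Remark.** Theorem 7.2 cannot be sharpened to an isomorphism over $\mathbb C$. By Proposition 7.3, Serre's conjugate varieties with different fundamental groups [Se] have equivalent categories of perverse sheaves. For non-normal varieties, the homeomorphism of Theorem 7.1 falls under the recent work of Castle and O'Gorman [CO], which reconstructs varieties up to normalization.

## Appendix on local triviality

This appendix proves the Morse-theoretic lemmas used in §§3 and 4. For a point of a smooth variety $Q$, let $\rho$ be the square of the distance to that point in an affine embedding of a neighbourhood, and put $B_\epsilon=\{\rho\le\epsilon\}$. Given a closed conic Lagrangian, $d\rho$ avoids it along $\partial B_\epsilon$ for all small $\epsilon>0$ [KS, 8.3.12].

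**Lemma A.1.** *Let $K$ be a family on $Q$ over $Z$. Suppose that $d\rho$ avoids $\operatorname{Char}(K_z)$ along $\partial B_\epsilon$ for all $z$ in an open set $W\subset Z$. Then the direct image on $W$ of $K|_{B_\epsilon\times W}$ has locally constant cohomology.*

*Proof.* The microsupport of $K\otimes\mathbb C_{B_\epsilon\times W}$ lies in $\operatorname{Char}(K)+\mathbb R\,d\rho$, where the second term occurs only on the boundary. By hypothesis, this set contains no covector $(0,\tau)$ with $\tau\ne0$. So the direct image has microsupport in the zero section [KS, §5.4]. ∎

**Lemma A.2.** *Let $k:Z\to\bar Z$ be a normal crossings compactification. Let $K$ be a family on $X$ over $Z$ whose map to the Chow variety extends to $\bar Z$, and let $L$ be a local system on $Z$. For $b\in\bar Z-Z$, the fibre of $k_*(K\otimes L)$ at $b$ lies in the triangulated category generated by the nearby cycles $\psi$ of $K$ along any one curve in $Z$ tending to $b$.*

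*Proof.* Let $W$ be a polydisc around $b$. The universal cover $\tilde W$ of $W\cap Z$ is contractible, with group $\mathbb Z^s$. Pull $K$ back to $\mathbb P\times\tilde W$, push it forward to $\mathbb P\times W$, and call the fibre at $b$ of the result $E$. The fibre of $k_*(K\otimes L)$ is $R\Gamma(\mathbb Z^s,E\otimes L)$. This is a finite iterated cone of sums of copies of $E$.

Lifting the curve to $\tilde W$ gives a map $E\to\psi$. We check that it is an isomorphism at each point $x$. For small $\epsilon$, the form $d\rho$ avoids the limit cycle at $b$ along $\partial B_\epsilon$. So it also avoids $\operatorname{Char}(K_z)$ there for all $z$ near $b$. By Lemma A.1, both stalks are the limit over $\epsilon$ of $R\Gamma(B_\epsilon,K_z)$, with $z$ on the curve and sufficiently close to $b$. ∎

**Lemma A.3.** *Let $Q$ and $Z$ be smooth, and let $N\in\mathrm D(Q\times Z)$. Suppose that the pullback of $N$ along every morphism from a smooth curve to $Z$ is a family. Then $N$ is a family over $Z$.*

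*Proof.* The set $\Sigma=\bigcup_z\operatorname{Char}(N_z)\times\{z\}$ is constructible. Its pullback to any curve is closed, being the image of a characteristic variety under a finite map. So $\Sigma$ is closed.

Fix a point $(x,z_0)$ and a small $\epsilon$. Since $\Sigma$ is closed, $d\rho$ avoids $\operatorname{Char}(N_z)$ along $\partial B_\epsilon$ for all $z$ in a neighbourhood $W$ of $z_0$. Let $R_\epsilon$ be the direct image on $W$ of $N|_{B_\epsilon\times W}$. It is semialgebraically constructible, and by Lemma A.1 it is locally constant along every complex algebraic curve.

A germ of a semialgebraic arc lies on a complex algebraic curve and lifts to its normalization. So $R_\epsilon$ is locally constant along all such arcs. In a triangulation adapted to $R_\epsilon$, every generization map is realized along an arc. Hence $R_\epsilon$ is locally constant.

Let $u$ be a local coordinate on $Z$ vanishing at $z_0$. Then
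$$(R\Gamma_{\operatorname{Re}u\ge0}N)_{(x,z_0)}=\varinjlim_\epsilon\,(R\Gamma_{\operatorname{Re}u\ge0}R_\epsilon)_{z_0}=0.$$
This holds at every point where $u=0$, so $\phi_uN=0$. By Theorem 1.1, $(0,du)\notin\operatorname{Char}(N)$. ∎
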